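\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\n{\mathfrak{n}}
\def\fa{\mathfrak{a}}
\def\z{\mathfrak{z}}
\def\p{\mathfrak{p}}
\def\OO{\mathcal{O}}
\def\PP{\mathcal{P}}
\def\wS{\widetilde{S}}
\def\bw{\mathbf{w}}
\def\bY{\mathbf{Y}}
\def\WF{\operatorname{WF}}
\def\Op{\operatorname{Op}}
\def\covol{\operatorname{covol}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{The Liv\v{s}ic theorem in top degree for commuting automorphisms
of nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an action of $\Z^k$ by ergodic automorphisms of a compact nilmanifold, we
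prove that a smooth function is a smooth coboundary of degree $k$ exactly when
it sums to zero over every finite orbit. This establishes, for these actions,
the periodic orbit part of the conjecture of A.~Katok and S.~Katok. For $k=1$ it
extends Veech's theorem from tori to nilmanifolds. The automorphisms need not be
hyperbolic or semisimple.
\end{abstract}

\section{Introduction}

In this paper we show that periodic orbits carry all the obstructions to the
top degree cohomological equation for commuting ergodic automorphisms of a
nilmanifold. For tori this was proved by Veech \cite{V} in rank one and by
A.~Katok and S.~Katok \cite{KK1}, \cite{KK2} in every rank. In \cite{KK1} it was
conjectured that top degree cohomology is determined by periodic orbits for all
the standard Anosov actions of $\Z^k$ and $\R^k$.

On a torus, the periodic points of a deep congruence level isolate a single
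orbit of frequencies. On a nilmanifold we repeat that argument along a chain of
quotients. It breaks down at a Heisenberg quotient on which the action has no
rational invariant isotropic subspace. There we use periodic points whose
periods are very short compared with their denominators, and compute the
correlation of their orbit sums with a test function. Finally, we assemble a
smooth solution from sums over cones in $\Z^k$, regarded as chains with
distributions as coefficients.

We begin with the setting. Let $N$ be a connected, simply connected nilpotent
Lie group with Lie algebra $\n$, let $\Gamma$ be a lattice, and let
$X=N/\Gamma$. The lattice gives $N$ a rational structure. The {\em rational
points} of $X$ are the images of the points of $N(\Q)$. They are dense, and they
have finite orbits under the automorphisms of $N$ that preserve $\Gamma$.

\begin{dfn}
An action of $S\cong\Z^k$ on $X$ by automorphisms is {\em totally ergodic} if no
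element $a\neq1$ of $S$ has a root of unity as an eigenvalue on $\n/[\n,\n]$.
A function on $X$ has {\em vanishing periods} if its sum over the $S$-orbit of
each rational point is zero.
\end{dfn}

By \cite{P}, total ergodicity means that every $a\neq 1$ is ergodic. We write
$\<f,g\>=\int_X f\bar g$ for the Haar probability measure, and we fix a basis
$a_1,\dots,a_k$ of $S$.

\begin{thm}\label{main}
Let $S\cong\Z^k$, $k\geq1$, act totally ergodically by automorphisms on a compact
nilmanifold $X$. For $f\in C^\infty(X)$ the following are equivalent.
\begin{enumerate}
\item There are $g_1,\dots,g_k\in C^\infty(X)$ with
$f=\sum_{i=1}^k(g_i\circ a_i-g_i)$.
\item The sum of $f$ over every finite $S$-orbit is zero.
\item $f$ has vanishing periods.
\item $\int_X f=0$ and $\sum_{a\in S}\<f\circ a,f\>=0$.
\end{enumerate}
\end{thm}

\begin{rem}
Statement 1 says that $f$ is zero in $H^k(S,C^\infty(X))$. As far as we know, the
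implication $2\Rightarrow1$ was previously available only for tori and, by
\cite{L} and \cite{LMM}, for a single Anosov automorphism. By averaging the
$g_i$, the equivalence of 1 and 2 passes to any infranilmanifold $X/F$ for which
$S$ normalizes the finite group $F$.
\end{rem}

The theorem has a dual form.

\begin{thm}\label{dual}
Under the same hypotheses, every $S$-invariant distribution on $X$ lies in the
weak closure of the span of the counting measures on finite orbits.
\end{thm}

The closest work on the conjecture beyond tori is that of Ram\'irez \cite{R1},
\cite{R2}. For certain Weyl chamber flows on quotients of products of rank one
groups he shows that the obstructions in top degree are the invariant
distributions, leaving open whether closed orbits suffice. On nilmanifolds,
Gorodnik and Spatzier \cite{GS1} proved that for one ergodic automorphism a
measurable solution of the cohomological equation can be replaced by a smooth
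one. This gives $4\Rightarrow1$ when $k=1$, but says nothing about periodic
orbits. Their exponential mixing theorem \cite{GS2} is an input to our proof.
For accessible partially hyperbolic maps there is the theory of \cite{KKo} and
\cite{W}, where the obstructions are attached to cycles of stable and unstable
paths instead of periodic orbits.

Several of our tools have earlier sources. Summing along a direction, and then
differentiating along the Lyapunov spaces which it does not expand, is the
method of Katok and Spatzier \cite{KS}. Wave front sets were applied to the sum
over the whole group by Guillarmou \cite{G} in rank one, and were combined with
the Koszul complex in \cite{GGHW}. Moduli for which a group of units has small
image were used by Rohrlich \cite{Ro} to prove nonvanishing of $L$-functions,
and short periods of quantized cat maps were exploited in \cite{FND}. We obtain
our moduli from Prachar's counting argument, in the form given in \cite{APR}.

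We do not treat Weyl chamber flows, actions with nonergodic elements, or the
part of the conjecture concerning degrees below $k$.

Throughout, $e(t)=\exp(2\pi it)$, and $A\ll B$ means that $A$ is at most a
constant times $B$.

\section{The solution of the coboundary equation}

We shall use the following theorem of \cite{GS2}. If $S$ is totally ergodic,
there is $\eta>0$ such that
\begin{equation}\label{mixing}
|\<f\circ a,g\>|\ll e^{-\eta|a|}\,\|f\|_{C^1}\|g\|_{C^1}
\qquad\text{whenever } \textstyle\int_X f=0 .
\end{equation}
So for smooth $f$ of mean zero the series $\Pi f=\sum_{a\in S}f\circ a$ defines a
distribution. This section is devoted to the following result.

\begin{thm}\label{solve}
If $f\in C^\infty(X)$ has mean zero and $\Pi f=0$, then
$f=\sum_i(g_i\circ a_i-g_i)$ with $g_i\in C^\infty(X)$.
\end{thm}

\subsection{A complex of distributions}

Our first lemma is the smooth counterpart of a theorem of Bengel and Schapira
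\cite{BS} on analytic wave front sets.

\begin{lem}\label{split}
Let $Z_1,Z_2$ be closed subsets of the cosphere bundle of $X$. A distribution $u$
with $\WF(u)\subset Z_1\cup Z_2$ is a sum $u_1+u_2$ with $\WF(u_i)\subset Z_i$.
\end{lem}

\begin{proof}
Let $U$ be the complement of $Z_1\cap Z_2$. Take $\varphi\in C^\infty(U)$ equal
to $1$ near $Z_1\cap U$ and to $0$ near $Z_2\cap U$, and a locally finite
partition of unity $(\rho_j)$ on $U$ with compact supports. Fix a linear
quantization $\Op$ such that $\Op(1)$ is the identity modulo smoothing operators
and $\Op(\rho)$ has microsupport in the support of $\rho$. Say $u\in H^s$. Then
$v_j=\Op(\varphi\rho_j)u$ lies in $H^s$, and
$\WF(v_j)\subset Z_1\cap\operatorname{supp}\rho_j$.

Choose operators $B_1,B_2,\dots$ of order zero so that every neighborhood of
every point contains the microsupport of some $B_l$ elliptic at that point.
Subtracting from $v_j$ a fine enough mollification (see \cite{H}, Theorem 8.2.3),
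we obtain $v_j'$ with $v_j-v_j'$ smooth, $\|v_j'\|_{H^s}\leq2^{-j}$, and
$\|B_lv_j'\|_{H^j}\leq2^{-j}$ for all $l\leq j$ such that the microsupport of
$B_l$ misses $\WF(v_j)$.

Put $u_1=\sum v_j'$. The wave front set of any tail $\sum_{j>J}v_j'$ lies in the
closure of $\bigcup_{j>J}\WF(v_j)$. Hence $\WF(u_1)\subset Z_1$. Moreover, near a
point of $Z_1\cap U$, the distribution $u_1$ agrees microlocally with
$\sum_{j\leq J}v_j$ for large $J$, and so with $u$. Thus
$\WF(u-u_1)\subset Z_2$.
\end{proof}

Identify $S$ with $\Z^k\subset\R^k$, and $\n$ with the right invariant vector
fields. Then $T^*X=X\times\n^*$ and $Y(f\circ a)=((aY)f)\circ a$. There is an
invariant decomposition $\n=\bigoplus_{\lambda\in\Xi}\n_\lambda$, indexed by a
finite set of linear forms on $\R^k$, such that
\begin{equation}\label{lyap}
|aY|\ll(1+|a|)^Ce^{\lambda(a)}|Y|,\qquad Y\in\n_\lambda .
\end{equation}
For $\Sigma\subset\Xi$ let $D_\Sigma$ be the space of distributions with wave
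front set in $X\times\bigoplus_{\lambda\in\Sigma}\n_\lambda^*$. It is
$S$-invariant, and $D_\emptyset=C^\infty(X)$.

The kernels of the nonzero $\lambda$, together with the coordinate hyperplanes,
cut $\R^k$ into relatively open cones $\sigma$, one of which is $\{0\}$. Orient
them, using the standard orientation in dimension $k$, and let $[\sigma:\tau]$
be the incidence numbers. Let $\Sigma(\sigma)$ be the set of $\lambda$ that are
positive on $\sigma$. If $\tau$ is a face of $\sigma$ then
$\Sigma(\tau)\subset\Sigma(\sigma)$. We therefore have a complex of $S$-modules
$$\mathcal C^p=\bigoplus_{\dim\sigma=p}D_{\Sigma(\sigma)},\qquad
(\delta u)_\sigma=\sum_\tau[\sigma:\tau]\,u_\tau ,$$
with $\mathcal C^0=C^\infty(X)$.

\begin{lem}\label{exact}
The sequence
$0\to\mathcal C^0\to\dots\to\mathcal C^k\to\mathcal D'(X)$, whose last arrow adds
the components, is exact.
\end{lem}

\begin{proof}
By Lemma \ref{split} we have
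$D_\Sigma\cap\sum_iD_{\Sigma_i}=\sum_iD_{\Sigma\cap\Sigma_i}$. Choose a vector
space complement $F_\Sigma$ to $\sum_{\Sigma'\subsetneq\Sigma}D_{\Sigma'}$ in
$D_\Sigma$. The $F_\Sigma$ are independent, as one sees by applying the identity
to a maximal $\Sigma$ occurring in a relation. Hence
$D_\Sigma=\bigoplus_{\Sigma'\subset\Sigma}F_{\Sigma'}$.

As a complex of vector spaces, $\mathcal C$ is thus a direct sum indexed by the
sets $\Sigma$. The summand for $\Sigma$ consists of the $F_\Sigma$-valued
cochains on the cones contained in
$$O_\Sigma=\{v\in\R^k:\lambda(v)>0\text{ for all }\lambda\in\Sigma\}.$$
It computes the compactly supported cohomology of $O_\Sigma$. This set is open
and convex, so it is empty or homeomorphic to $\R^k$. In the second case the
cohomology is $F_\Sigma$, in degree $k$, and the isomorphism is given by adding
components.
\end{proof}

\subsection{Cones with distributions as coefficients}

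Let $C_*(\R^k)$ be the chain complex of the unit cubulation. For an $S$-module
$V$ put $K_p(V)=C_p(\R^k)\otimes_{\Z[S]}V$, a sum of $\binom kp$ copies of $V$.
The boundary $\partial:K_1(C^\infty(X))\to C^\infty(X)$ sends $(g_i)$ to
$\sum(g_i\circ a_i-g_i)$.

\begin{proof}[Proof of Theorem \ref{solve}]
Translate all cones by one small generic vector. For a $p$-dimensional cone
$\sigma$, let $c_\sigma$ be the infinite cubical $p$-chain in which the
coefficient of a cube is the intersection number of its dual cube with the
translate of $\sigma$. These coefficients are $0$ or $\pm1$, and $c_\sigma$
stays within bounded distance of $\sigma$. With suitable orientations of the
dual cubes, $\partial c_\sigma=\sum[\sigma:\tau]c_\tau$, the chain $c_{\{0\}}$ is
the origin, and the $k$-dimensional $c_\sigma$ add up to the sum of all
$k$-cubes.

By \eqref{mixing}, $c_\sigma\otimes f$ converges in $K_p(\mathcal D'(X))$. Each of
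its components $u$ is a signed sum of the $f\circ a$ over points $a$ near
$\sigma$. Let $Y\in\n_\lambda$ with $\lambda\leq0$ on $\sigma$. By \eqref{lyap},
for these $a$ the mean zero functions $(aY)^rf$ have $C^1$ norms growing
polynomially in $|a|$. By \eqref{mixing}, $Y^ru$ lies in the dual of $C^1(X)$ for
every $r$. Microlocal ellipticity now shows that every covector in $\WF(u)$
annihilates $Y$. So $u\in D_{\Sigma(\sigma)}$, and we have elements
$$z_p=(c_\sigma\otimes f)_{\dim\sigma=p}\in K_p(\mathcal C^p),\qquad
\partial z_p=\delta z_{p-1},\qquad z_0=f .$$

The components of $z_k$ add up to $\Pi f=0$. By Lemma \ref{exact},
$z_k=\delta y_k$ with $y_k\in K_k(\mathcal C^{k-1})$. Put $y_{k+1}=0$. If
$z_p-\partial y_{p+1}=\delta y_p$, then
$$\delta(z_{p-1}-\partial y_p)=\partial(z_p-\delta y_p)
=\partial\partial y_{p+1}=0 .$$
For $p>1$, exactness gives $y_{p-1}\in K_{p-1}(\mathcal C^{p-2})$ with
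$z_{p-1}-\partial y_p=\delta y_{p-1}$. For $p=1$ it gives $f=\partial y_1$, and
$y_1$ lies in $K_1(C^\infty(X))$.
\end{proof}

\section{Separation of orbits at deep congruence level}

Let $A$ be a connected, abelian, normal, rational subgroup of $N$, invariant under
$S$, with Lie algebra $\fa$. Each orbit $Ax$ is a torus with origin $x$. Call
$\psi\in\fa^*$ a {\em frequency at} $x$ if $ux\mapsto e(\psi(\log u))$ is a well
defined character of this torus, and let $\hat f(x,\psi)$ be the corresponding
Fourier coefficient of $f$. Automorphisms act on frequencies by
$a\psi=\psi\circ a^{-1}$, and
$$\widehat{f\circ a}\,(x,\psi)=\hat f(ax,a\psi).$$
The next lemma is a relative form of the toral argument of \cite{V} and
\cite{KK1}.

\begin{lem}\label{separate}
Let $f$ be continuous, with vanishing periods and with absolutely convergent
Fourier series on every $A$-orbit. If $x$ is rational and $\psi$ is a frequency
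at $x$, then the sum of $\hat f$ over the $S$-orbit of $(x,\psi)$ is zero.
\end{lem}

\begin{proof}
The stabilizer $S_x$ has finite index and acts by automorphisms on the torus
$Ax$. Let $h$ be the restriction to $Ax$ of $\sum f\circ a$, where $a$ runs over
representatives of $S/S_x$. Torsion points of $Ax$ are rational points of $X$, so
$h$ sums to zero over each of their $S_x$-orbits. The sum in the statement equals
$\sum_{\psi'\in S_x\psi}\hat h(\psi')$.

Let $\Lambda$ be the lattice of frequencies at $x$. The sum of the characters in
the image of $S_x\psi$ in $\Lambda/q\Lambda$ is an $S_x$-invariant function on the
$q$-torsion points, hence is orthogonal there to $h$. This says that
$$\sum_{\psi'\in S_x\psi+q\Lambda}\hat h(\psi')=0 .$$
By the theorem of Remeslennikov and Formanek (\cite{Se}, Chapter 4), nonconjugate
elements of the polycyclic group $\Lambda\rtimes S_x$ stay nonconjugate in some
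finite quotient. Hence $\bigcap_q(S_x\psi+q\Lambda)=S_x\psi$. Let $q$ tend to
infinity through the factorials.
\end{proof}

\begin{cor}\label{mean}
A smooth function with vanishing periods has mean zero.
\end{cor}

\begin{proof}
Take for $A$ the center $Z$, and $\psi=0$. The average of $f$ over the $Z$-orbits
then has vanishing periods on $N/Z\Gamma$. Repeat until the quotient is a point.
\end{proof}

\section{Moduli with short periods}

In this section $K$ is a number field with ring of integers $\OO$, and
$\mu_1,\dots,\mu_m:S\to\OO^\times$ are injective homomorphisms. A {\em Frobenius
condition} is a finite Galois extension $E/K$ together with a conjugacy class in
its Galois group. A prime $\p$ of $K$ {\em satisfies} it if $\p$ is unramified
and of degree one over $\Q$, is unramified in $E$, and has that class as its
Frobenius. We write $p$ for the rational prime below $\p$, so that
$\OO/\p^r=\Z/p^r$.

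\begin{lem}\label{supply}
Fix a Frobenius condition. For every large $j$ there is a positive integer
$L\leq\exp(2^j)$ such that at least $16^j$ primes $p$ with $p-1\mid L$ lie below a
prime satisfying the condition.
\end{lem}

\begin{proof}
Enlarge $E$ to be Galois over $\Q$ and lift an element of the class to
$\sigma\in\operatorname{Gal}(E/K)$. It suffices to consider the rational primes
whose Frobenius class in $\operatorname{Gal}(E/\Q)$ is that of $\sigma$. Let
$c>0$ be their density, and $\pi_\sigma(x;d)$ the number of them that are at most
$x$ and congruent to $1$ modulo $d$. By the theorem of Murty and Murty \cite{MM},
there is $\theta>0$ such that for every $B$
$$\sum_{d\leq x^\theta,\ E\cap\Q(\zeta_d)=\Q}
\Big|\pi_\sigma(x;d)-\frac{c\,\pi(x)}{\varphi(d)}\Big|\ll\frac{x}{(\log x)^B}.$$

Put $x=\exp(2^{j-1})$. Let $P\leq x$ be the product of the primes up to
$\frac12\log x$ that are unramified in $E$. Let $d$ run over the products of six
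distinct such primes. There are $\gg(\log x/\log\log x)^6$ values of $d$. For
each of them $\pi_\sigma(x;d)\gg x/(\varphi(d)\log x)$, and there are
$\gg x\varphi(d)/P$ positive integers $l\leq x$ with $\gcd(l,P)=P/d$. We obtain
$$\gg\frac{x^2}{P}\cdot\frac{(\log x)^5}{(\log\log x)^6}$$
distinct pairs $(p,l)$ for which $l(p-1)$ is a multiple of $P$ not exceeding
$x^2$. One value $L$ therefore arises from at least $(2\log x)^4=16^j$ pairs, and
these have distinct $p$.
\end{proof}

There are countably many Frobenius conditions. Attach one to each $j\geq j_0$,
with $j_0$ large, so that the lemma applies at $j$ and each condition occurs
infinitely often. For each $j$ in turn, select from the primes given by the
lemma $m$ sets $\PP_{1j},\dots,\PP_{mj}$ of $8^j$ primes each. We do this without
using any residue characteristic twice, and avoiding any prescribed finite set.
The members of $\PP_{ij}$ have {\em index} $i$ and {\em level} $j$.

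We next shrink these sets to obtain the following property.
\begin{equation}\label{stable}
\parbox{0.82\textwidth}{If $a\in S$ and $\mu_i(a)\equiv1$ modulo all but at most
$j2^j$ primes of $\PP_{ij}$, then $\mu_i(a)\equiv1$ modulo all of them.}
\end{equation}
Whenever some $a$ violates this, delete its exceptional primes. The image of $S$
in $\prod_{\p\in\PP_{ij}}(\OO/\p)^\times$ starts with order at most
$L^k\leq\exp(k2^j)$, and each deletion divides the order by at least $2$. So at
most $2kj4^j$ primes are deleted, and at least $8^j/2$ remain.

Let $Q_J$ be the product of the $p$ over all the primes of level at most $J$.
Define $u_J:S\to(\Z/Q_J)^\times$ by $u_J(a)\equiv\mu_i(a)\bmod\p$ for $\p$ of
index $i$, and let $U_J$ be its image. Then
\begin{equation}\label{order}
|U_J|\leq\exp(k2^{J+1}).
\end{equation}
On a given finite subset of $S$ the map $u_J$ is injective for large $J$.

\begin{dfn}
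An element $u\in(\Z/Q_J)^\times$ has {\em height at most} $H$ if for each $i$
there are $\beta_i,\gamma_i\in\OO$, with $\gamma_i\neq0$ and with all conjugates
bounded by $H$, such that $\gamma_iu\equiv\beta_i$ modulo every prime of index
$i$ and level at most $J$.
\end{dfn}

\begin{lem}\label{count}
Let $\epsilon>0$. For $H\geq2$, a coset of $U_J$ in $(\Z/Q_J)^\times$ contains
$O(H^\epsilon)$ elements of height at most $H$, uniformly in $J$ and in the
coset.
\end{lem}

\begin{proof}
A nonzero element of $\OO$ with conjugates bounded by $2H^2$ lies in at most
$C_1\log H$ primes. Let $j\geq j_0$ be minimal with $j2^j\geq C_1\log H$. Then
$2^j=o(\log H)$ as $H\to\infty$, so $|U_j|\ll H^\epsilon$ by \eqref{order}. This
settles the case $J\leq j$.

For $J>j$ it suffices to show that two elements $u,u'$ of the coset, of height at
most $H$ and congruent modulo $Q_j$, are equal. The number
$\beta_i\gamma_i'-\beta_i'\gamma_i$ lies in all primes of $\PP_{ij}$, so it is
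zero. Hence $u\equiv u'$ modulo each prime of index $i$ not dividing
$\gamma_i\gamma_i'$. There are at most $j2^j$ exceptions, and $u/u'\in U_J$. By
\eqref{stable} there are no exceptions of level greater than $j$.
\end{proof}

The proof of the next lemma follows Chevalley's argument \cite{C} for the
congruence subgroup property of unit groups.

\begin{lem}\label{bounded}
For each $H$ there is a finite set $S_H\subset S$ such that, for large $J$, every
element of $U_J$ of height at most $H$ belongs to $u_J(S_H)$.
\end{lem}

\begin{proof}
There are finitely many choices of $(\beta_i,\gamma_i)_i$. Fix one, and call
$a\in S$ a $J$-solution if $u_J(a)$ satisfies the corresponding congruences. We
may assume that $J$-solutions exist for all $J$. Then
$\tau_i=\beta_i/\gamma_i\neq0$. Let $\Delta\subset K^\times$ be generated by the
$\tau_i$ and the $\mu_i(S)$, and let $\Delta^{(n)}$ be its subgroup of $n$-th
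powers. We claim that for each $n$, if $J$ is large, every $J$-solution satisfies
\begin{equation}\label{power}
\mu_i(a)\tau_i^{-1}\in\Delta^{(n)},\qquad 1\leq i\leq m .
\end{equation}

The elements of $K^\times$ having a positive power in $\Delta$ form a finitely
generated group. So there is $l$ such that the elements of $\Delta$ which are
$l$-th powers in $K$ lie in $\Delta^{(n)}$. Let $E$ be obtained from $K$ by
adjoining all $2l$-th roots of all elements of $\Delta$. For large $J$, each
conjugacy class of $\operatorname{Gal}(E/K)$ is the Frobenius of a prime of index
$i$ and level at most $J$ not dividing $2l\gamma_i$. The number
$y=\mu_i(a)\tau_i^{-1}$ is $1$ modulo these primes. So every element of
$\operatorname{Gal}(E/K)$ fixes a $2l$-th root of $y$, and $y$ is a $2l$-th power
in almost all completions of $K$. By the Grunwald--Wang theorem (\cite{AT},
Chapter X) such an element is an $l$-th power in $K$. This proves \eqref{power}.

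Subgroups of finitely generated abelian groups are closed in the profinite
topology and inherit their own profinite topology. Hence there is a unique
$a_0\in S$ with $\mu_i(a_0)=\tau_i$ for all $i$. Moreover, for any given $n'$ and
large $J$, every $J$-solution $a$ differs from $a_0$ by an $n'$-th power in $S$.
Choose $n'$ divisible by $p-1$ for all the primes dividing some $\gamma_i$. Then
$u_J(a)$ and $u_J(a_0)$ agree at those primes, and they agree at the others
because both equal $\tau_i$ there. Let $S_H$ be the set of the $a_0$ so obtained.
\end{proof}

\section{Periodic points on Heisenberg nilmanifolds}

In this section $N$ is a Heisenberg group, with one dimensional center $Z$ and
$\z=\operatorname{Lie}Z$. We assume that $S$ is nontrivial and totally ergodic. We
also suppose given an abelian group $\wS\supset S$ which acts on $X$ by
automorphisms, trivially on $\z$ and semisimply on $\n/\z$. Fix a nonzero
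frequency $\chi$ of the central torus, and let $C^\infty_\chi$ be the space of
smooth functions with $\phi(zx)=e(\chi(\log z))\phi(x)$ for $z\in Z$.

\begin{prop}\label{heis}
Let $f=\sum_\nu f_\nu\circ b_\nu$, where $b_\nu\in\wS$, $f_\nu\in C^\infty_\chi$
and $\sum\|f_\nu\|_{C^1}<\infty$. If $f$ has vanishing periods, then
$\sum_{a\in S}\<f\circ a,g\>=0$ for all $g\in C^\infty_\chi$.
\end{prop}

\subsection{The periodic points}

For $a\neq1$ in $S$, the image $W$ of $a-1$ is a rational $\wS$-invariant
complement to $\z$. Put $m=\dim W$ and $\omega(v,w)=\chi([v,w])$. Lifting all
functions to a finite cover, we may assume that
$\Gamma=\exp(\Lambda\oplus\z_\Z)$, where $\Lambda\subset W$ and $\z_\Z\subset\z$
are invariant lattices and $[\Lambda,\Lambda]\subset2\z_\Z$. In particular
$\omega$ is integral on $\Lambda$.

For a suitable number field $K$, choose a basis $Y_1,\dots,Y_m$ of $W\otimes K$
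consisting of eigenvectors of $\wS$ in $\Lambda\otimes\OO$. Their eigenvalues
$\mu_i:\wS\to\OO^\times$ are injective on $S$. Carry out the construction of
Section 4, avoiding the primes modulo which some $Y_i$ vanishes. The formula
defining $u_J$ extends it to $\wS$.

Write $Q=Q_J$. Choose $Y\in\Lambda$ with $Y\equiv Y_i\bmod\p^2$ for every prime
of index $i$ and level at most $J$. Then $Y/Q$ has order $Q$ in $W/\Lambda$.
Define rational points
$$x_n=\exp(nY/Q)\Gamma,\qquad n\in\Z/Q .$$
For $b\in\wS$ we have $bY=uY+Q^2\lambda$, where $\lambda\in\Lambda$ and the
integer $u$ represents $u_J(b)$. Since
$$\exp(nbY/Q)=\exp(nuY/Q)\exp(nQ\lambda)\exp(-\tfrac12n^2u[Y,\lambda]),$$
we get
\begin{equation}\label{mult}
bx_n=x_{u_J(b)n}.
\end{equation}

If $\xi$ is a nonzero integral linear form on $\Lambda$, then $\xi(Y_i)\neq0$ for
some $i$. Counting the prime divisors of this number, we find that for large $J$
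\begin{equation}\label{nosmall}
\xi\neq0,\quad\xi(Y)\equiv0\bmod Q\quad\Longrightarrow\quad\log|\xi|\gg8^J .
\end{equation}
In particular the points $nY/Q$ become equidistributed in $W/\Lambda$ as
$J\to\infty$.

\subsection{The correlation estimate}

Fix $g\in C^\infty_\chi$ with $\|g\|_{C^1}\leq1$. For $\phi\in C^\infty_\chi$ and
$u\in(\Z/Q)^\times$ put
$$c(\phi;u)=\frac1Q\sum_{n\bmod Q}\phi(x_{un})\overline{g(x_n)} .$$

\begin{lem}\label{weyl}
There is a constant $C$ with the following property for all large $J$. If
$\|\phi\|_{C^1}\leq1$, $2\leq R\leq2|U_J|^2$ and $|c(\phi;u)|\geq1/R$, then $u$
has height at most $R^C$.
\end{lem}

\begin{proof}
Represent $u$ by an integer. Put $\Psi(n)=\phi(x_{un})\overline{g(x_n)}$ and
$\bY=(Y,uY)$. In $W^2$ consider the lattice $\mathcal L=\Lambda^2+\Z\,\bY/Q$ and
the symplectic form
$$\Omega((v,v'),(w,w'))=\omega(v',w')-\omega(v,w).$$
The homomorphism $\kappa(\bw)=\Omega(\bY,\bw)$ is integral on $\mathcal L$.

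Let $\bw=(w,w')\in\mathcal L$ be congruent to $h\bY/Q$ modulo $\Lambda^2$. There
is $z\in Z$, independent of $n$, with
$$x_{n+h}=z\exp([nY/Q,w])\exp(w)\,x_n .$$
The same formula, with $un$, $uh$ and $w'$, applies to $x_{u(n+h)}$. Hence
$$\Psi(n+h)=\zeta\,e(n\kappa(\bw)/Q)\,\big(\Psi(n)+O(|\bw|)\big)$$
for a constant $\zeta$ of modulus one. Let $\rho=c_0/R$, with $c_0$ a small
constant. Averaging over $n$, we see that for $|\bw|\leq\rho$ the Fourier
coefficient of $\Psi$ at $-\kappa(\bw)$ has modulus at least $1/(2R)$. By Bessel's
inequality, $\kappa$ takes at most $4R^2$ values modulo $Q$ on such vectors.

A fundamental parallelepiped for $\Lambda^2$ contains $Q$ points of $\mathcal L$.
Some subset of it of diameter $\rho$ contains $\gg\rho^{2m}Q$ of them. Among
these keep a largest class on which $\kappa$ is constant modulo $Q$, and subtract
one of its members. This gives a set $B\subset\mathcal L$ with
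$|B|\gg R^{-2m-2}Q$, whose elements have length at most $\rho$, are distinct
modulo $\Lambda^2$, and satisfy $\kappa\equiv0\bmod Q$.

If $\bw_i\equiv h_i\bY/Q$ for $i=1,2$, then
$$\Omega(\bw_1,\bw_2)\equiv
\frac{h_1\kappa(\bw_2)-h_2\kappa(\bw_1)}{Q}\pmod\Z .$$
So $\Omega$ is integral on $B\times B$, and it vanishes there because $\rho$ is
small. The span $V$ of $B$ is therefore isotropic, and $\dim V\leq m$.

As $V$ is spanned by vectors of $\mathcal L$ of length at most one,
$|B|\ll1/\covol(V\cap\mathcal L)$. Write $Q/r$ for the index of $V\cap\Lambda^2$
in $V\cap\mathcal L$. It is at least $|B|$. Consequently
$$r\ll R^{2m+2},\qquad\covol(V\cap\Lambda^2)\ll R^{2m+2},\qquad
r\bY/Q\in V+\Lambda^2 .$$
The integral forms vanishing on $V$ make up a lattice of rank at least $m$ and
covolume $\ll R^{2m+2}$. By Minkowski's theorem it contains $m$ independent
vectors of size $R^{O(1)}$. Multiplying them by $r$, we obtain integral
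$m\times m$ matrices $M,M'$ of size $R^{O(1)}$ such that $(M\ M')$ has rank $m$
and
$$MY\equiv uM'Y\pmod Q .$$

If $M'$ were singular, a combination of the rows would give a nonzero form $\xi$
of size $R^{O(1)}$ with $\xi(Y)\equiv0\bmod Q$. Since $\log R\ll2^J$ by
\eqref{order}, this contradicts \eqref{nosmall}. So $d=\det M'\neq0$, and the
integral matrix $t=d\,M'^{-1}M$ satisfies $tY\equiv udY\bmod Q$. For each $i$
choose a coordinate $l_i$ with $l_i(Y_i)\neq0$. The numbers $\beta_i=l_i(tY_i)$
and $\gamma_i=d\,l_i(Y_i)$ show that $u$ has height $R^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{heis}]
Let $\|\phi\|_{C^1}\leq1$ and let $J$ be large. By Lemmas \ref{weyl} and
\ref{count}, for $2\leq R\leq2|U_J|^2$ each coset $\mathcal U$ of $U_J$ contains
$O(R^{1/2})$ elements with $|c(\phi;u)|\geq1/R$. Summing dyadically, we get for
every $R\geq1$
\begin{equation}\label{tail}
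\sum_{u\in\mathcal U,\ |c(\phi;u)|\leq1/R}|c(\phi;u)|\ll R^{-1/2}+|U_J|^{-1},
\end{equation}
uniformly in $\phi$, $J$ and $\mathcal U$.

Fix $R$. By Lemmas \ref{weyl} and \ref{bounded}, for large $J$ the elements of
$U_J$ omitted from \eqref{tail} come from a fixed finite subset of $S$. For fixed
$a\in S$ the product $(\phi\circ a)\bar g$ is a function on $W/\Lambda$. So by
\eqref{mult} and equidistribution, $c(\phi;u_J(a))\to\<\phi\circ a,g\>$. Recall
that $u_J$ is eventually injective on any finite set. Letting $J$, then the
finite set, and then $R$ tend to infinity, we conclude that
\begin{equation}\label{limit}
\sum_{u\in U_J}c(\phi;u)\longrightarrow\sum_{a\in S}\<\phi\circ a,g\>
\qquad\text{for every }\phi\in C^\infty_\chi .
\end{equation}

Since $f$ has vanishing periods, \eqref{mult} gives $\sum_{u\in U_J}f(x_{un})=0$
for every $n$. Hence
$$\sum_\nu\sum_{u\in U_J}c(f_\nu\circ b_\nu;u)=0 .$$
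We have $c(f_\nu\circ b_\nu;u)=c(f_\nu;u_J(b_\nu)u)$. By \eqref{tail} with $R=1$,
the moduli of the terms of the inner sum add up to $O(\|f_\nu\|_{C^1})$,
uniformly in $J$ and $\nu$. We may therefore apply \eqref{limit} term by term,
and obtain $\sum_\nu\sum_a\<f_\nu\circ b_\nu\circ a,g\>=0$. By Fatou's lemma this
double series converges absolutely, and the proposition follows.
\end{proof}

\section{The vanishing theorem}

We now prove that vanishing periods force $\Pi f=0$, by induction on $\dim N$. In
the presence of Jordan blocks the induction does not preserve smoothness, so we
work in a larger class of functions.

\subsection{Admissible functions}

A {\em split envelope} of $S$ is a finitely generated abelian group
$\wS=\wS_s\times\wS_u$ containing $S$ and acting on $X$ by automorphisms, such
that $\wS_s$ acts semisimply and $\wS_u$ unipotently on $\n$. The action of $\wS$
need not be faithful or totally ergodic.

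\begin{dfn}
A function on $X$ is {\em admissible} if it can be written as
$\sum_\nu f_\nu\circ b_\nu$, with $b_\nu\in\wS$ and
$\sum_\nu\|f_\nu\|_{C^r}<\infty$ for every $r$.
\end{dfn}

We shall twice use the following consequence of Kronecker's theorem. Suppose an
abelian group acts on a lattice, with joint eigenvalues $\theta$. Then
$b\mapsto(\log|\theta(b)|)_\theta$ has discrete image, and its kernel consists of
the elements whose eigenvalues are all roots of unity. Since determinants are
$\pm1$, the norm of this vector is comparable to its largest coordinate.

\begin{lem}\label{growth}
Fix a frequency $\chi$ of the central torus of $X$. Each $\chi'\in\wS\chi$ equals
$b\chi$ for some $b\in\wS$ whose norm on $\n$ is at most $(2+|\chi'|)^{O(1)}$.
\end{lem}

\begin{proof}
Let $V$ be the span of $\wS\chi$, and let $\chi'=b\chi$ with $b=b_sb_u$. As $V$
has a basis of translates of $\chi$, the norm of $b$ on $V$ is $O(|\chi'|)$. The
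same bound holds for the eigenvalues of $b_s$ on $V$. By Kronecker's theorem and
semisimplicity, after multiplying $b_s$ by an element acting trivially on $V$ we
may assume it has word length $O(\log(2+|\chi'|))$. Then $b_s^{\pm1}$ is
polynomially bounded on $\n$, and so $b_u$ is polynomially bounded on $V$.

The map $b_u\mapsto\log(b_u|V)$ is a homomorphism onto a finitely generated,
hence discrete, group of rational matrices. After a similar modification, $b_u$
has polynomially bounded word length. Its norm on $\n$ is bounded by a polynomial
in its word length.
\end{proof}

\subsection{An invariant abelian normal subgroup}

\begin{prop}\label{abelian}
Suppose that $S$ is nontrivial and totally ergodic, that the center $\z$ of $\n$
is one dimensional, and that $\wS$ acts trivially on it. Suppose there is a
rational $\wS$-invariant abelian ideal $\fa\supsetneq\z$ with
$[\n,\fa]\subset\z$. Let $f=\sum f_\nu\circ b_\nu$ be admissible with vanishing
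periods, where all $f_\nu$ have the same central frequency $\chi\neq0$. Then
$\sum_{a\in S}\<f\circ a,g\>=0$ for every smooth $g$ of central frequency $\chi$.
\end{prop}

\begin{proof}
Let $\mathcal E$ be the affine space of the $\psi\in\fa^*$ extending $\chi$. The
map $Y\mapsto\chi([Y,\cdot\,])$ is an equivariant surjection from $\n/[\n,\n]$
onto its space of translations $(\fa/\z)^*$. So each $a\neq1$ in $S$ has exactly
one fixed point in $\mathcal E$. By commutativity this point $\psi_0$ is fixed by
$\wS$, and $S$ acts freely on its complement.

The group $N$ acts on $\mathcal E$ transitively by translations. Use the notation
of Section 3 with $A=\exp\fa$. The frequencies at $x$ lying in $\mathcal E$ form a
translate of a fixed lattice. The pairs $(x,\psi)$ with $\psi\in\mathcal E$ a
frequency at $x$ form a covering space $\widehat X$ of $X$, and the lift of Haar
measure projects to a multiple of Lebesgue measure on $\mathcal E$. For smooth
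$\phi$, the function $\hat\phi$ is continuous on $\widehat X$ and
$|\hat\phi(x,\psi)|\ll\|\phi\|_{C^r}(1+|\psi|)^{-r}$. In particular Lemma
\ref{separate} applies to $f$.

For each joint eigenvalue $\theta$ of $\wS$ on $(\fa/\z)^*$, choose a nonzero
complex valued linear form $l_\theta$ with $l_\theta(bv)=\theta(b)l_\theta(v)$.
Put $d(\psi)=\min_\theta|l_\theta(\psi-\psi_0)|$. Then
$$|b\psi-\psi_0|\gg d(\psi)\max_\theta|\theta(b)| .$$
The logarithms of the $|\theta|$ embed $S$ discretely. Hence, uniformly in
$b\in\wS$, the number of $a\in S$ with $|ba\psi-\psi_0|\leq R$ is
$\ll(1+\log^+(R/d(\psi)))^k$. It follows that
$$\sum_\nu\sum_{a\in S}|\hat f_\nu(b_\nu ax,b_\nu a\psi)|
\ll(1+|\log d(\psi)|)^k,$$
and that the series
$$\Phi(x,\psi)=\sum_{a\in S}\hat f(ax,a\psi)$$
converges locally uniformly on the open set of full measure where $d(\psi)>0$. By
Lemma \ref{separate}, $\Phi$ vanishes at the points of this set with $x$
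rational. These are dense, so $\Phi=0$ there.

Finally, $(1+|\log d|)^k|\hat g|$ is integrable on $\widehat X$. By Parseval's
formula on the $A$-orbits and Fubini's theorem,
$\sum_a\<f\circ a,g\>=\int_{\widehat X}\Phi\,\overline{\hat g}=0$.
\end{proof}

\subsection{The induction}

\begin{thm}\label{vanishing}
Let $S\cong\Z^k$, $k\geq0$, be totally ergodic with split envelope $\wS$. Let $f$
be admissible with vanishing periods, and suppose that for all smooth $g$
\begin{equation}\label{summable}
\sum_{a\in S}|\<f\circ a,g\>|\ll\|g\|_{C^1}.
\end{equation}
Then $\sum_{a\in S}\<f\circ a,g\>=0$ for all smooth $g$.
\end{thm}

\begin{proof}
If $N$ or $S$ is trivial, then $f$ vanishes at all rational points, so $f=0$.
Otherwise write $\phi_\chi$ for the component of central frequency $\chi$ of a
function $\phi$. By \eqref{summable} we may assume that $g=g_\chi$ for one
$\chi$. Let $S_\chi$ and $\wS_\chi$ be the stabilizers of $\chi$. An element fixes
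$\chi$ only if its semisimple and unipotent parts do, so $\wS_\chi$ is a split
envelope of $S_\chi$. Choose coset representatives and put
$$F=\sum_{a\in S/S_\chi}(f\circ a)_\chi .$$
The series converges uniformly, because $\sum_{\chi'}\|f_{\chi'}\|_\infty<\infty$.
We check that $F$ satisfies the hypotheses of the theorem for $S_\chi$ and
$\wS_\chi$.

By Lemma \ref{separate}, with $A$ the center, $F$ has vanishing periods for
$S_\chi$. The bound \eqref{summable} for $f$ implies the same bound for $F$, and
$$\sum_{a\in S}\<f\circ a,g\>=\sum_{s\in S_\chi}\<F\circ s,g\>.$$
To see that $F$ is admissible, expand it into the terms
$(f_\nu)_{\chi'}\circ b_\nu a$, where $\chi'=b_\nu a\chi$. For fixed $\nu$ these
$\chi'$ are distinct. Write $b_\nu a=b'b''$, where $b'$ is the element given by
Lemma \ref{growth} for $\chi'$, and $b''\in\wS_\chi$. The functions
$(f_\nu)_{\chi'}\circ b'$ have central frequency $\chi$. Their $C^r$ norms are
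summable over $\nu$ and $\chi'$, since $b'$ grows polynomially and Fourier
components of smooth functions decay rapidly.

Let $Z_\chi$ be the connected central subgroup with Lie algebra $\ker\chi$. The
functions $F$ and $g$, and the terms just described, descend to $N/Z_\chi\Gamma$.
There $S_\chi$ is totally ergodic, and rational points lift to rational points.
If $Z_\chi$ is nontrivial, we conclude by induction.

There remains the case $\dim\z=1$, $\chi\neq0$. Then $\wS_\chi$ acts trivially on
$\z$. We may assume that $S_\chi$ is nontrivial, so that $N$ is not abelian. Let
$\n=\n^1\supset\dots\supset\n^s=\z$ be the lower central series. If $s\geq3$,
apply Proposition \ref{abelian} to $F$ with $\fa=\n^{s-1}$.

If $s=2$, then $N$ is a Heisenberg group. Suppose some $b\in\wS_\chi$ acts on the
symplectic space $\n/\z$ by a nontrivial unipotent map. The image of the last
nonzero power of $\log b$ is rational, invariant and isotropic, and we apply
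Proposition \ref{abelian} to its inverse image $\fa$. If there is no such $b$,
then $\wS_\chi$ acts semisimply on $\n/\z$, and Proposition \ref{heis} applies.
\end{proof}

\section{The Liv\v{s}ic theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The implications $1\Rightarrow2\Rightarrow3$ are immediate.

Assume 3. By Corollary \ref{mean}, $f$ has mean zero. Let $\wS$ be generated by
the semisimple and unipotent parts of the $a_i$. These are commuting rational
automorphisms whose eigenvalues are algebraic units, so they preserve a lattice
in $\n(\Q)$. The exponential of a sufficiently divisible multiple of this lattice
is an $\wS$-invariant subgroup of finite index in $\Gamma$. On the corresponding
finite cover, $\wS$ is a split envelope of $S$. The lift of $f$ is admissible, has
vanishing periods, and satisfies \eqref{summable} by \eqref{mixing}. Theorem
\ref{vanishing} gives $\Pi f=0$, which implies 4.

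Assume 4. On smooth functions of mean zero, the form
$\sum_a\<\phi\circ a,\phi\>$ is nonnegative, since it is the limit of
$|B|^{-1}\|\sum_{a\in B}\phi\circ a\|_2^2$ over large cubes $B\subset S$. The
Cauchy--Schwarz inequality gives $\Pi f=0$, and Theorem \ref{solve} gives 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dual}]
A smooth function annihilated by the measures on finite orbits is a smooth
coboundary, so every invariant distribution annihilates it. Apply the
Hahn--Banach theorem.
\end{proof}

Our last example shows that the Heisenberg case, where the action is not
hyperbolic, is reached even when one starts from an Anosov action.

\begin{ex}
Let $\Gamma$ be the group $\Z[\sqrt2]^2\times\Z[\sqrt2]$ with product
$$(v,t)(v',t')=(v+v',\,t+t'+\det(v,v')).$$
It is a lattice in a product of two real Heisenberg groups. Let $a_1$ act on $v$
by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and fix $t$. Let
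$a_2(v,t)=(\varepsilon v,\varepsilon^2t)$, where $\varepsilon=1+\sqrt2$. The
resulting action of $\Z^2$ is totally ergodic, and $a_2$ is Anosov. The stabilizer
of every nonzero central frequency is generated by $a_1$. So the first step of
the induction leads to a five dimensional Heisenberg nilmanifold on which $a_1$
fixes the center, and it is there that Proposition \ref{heis} is used.
\end{ex}

\end{document}
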